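\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\Ysm}{Y_{\mathrm{smooth}}}
\newcommand{\Ys}{Y_{\mathrm{sing}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cor}{Cor}
\numberwithin{equation}{section}

\begin{document}
\title[Weak Approximation for Cubic Hypersurfaces]{Weak Approximation for Cubic Hypersurfaces of Small Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study geometrically integral, non-conical cubic hypersurfaces over a number field that have a rational point, with no restriction on the singular locus. In dimension at least 5 we prove weak approximation for the smooth locus at the non-real places. In dimension at least 4, and for smooth threefolds, we prove it at all places up to a bounded power of 2 in the group law on plane sections. The latter range is best possible.
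\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field and let $Y\subset\PP^{n-1}_k$ be a geometrically integral, non-conical hypersurface defined by a cubic form $C$. For a finite set of places $S$ put $k_S=\prod_{\nu\in S}k_\nu$. We call a point of $\Ysm(k_S)$ \emph{approximable} if it lies in the closure of $\Ysm(k)$. When $\Ysm(k)\neq\emptyset$, \emph{weak approximation} means that every point is approximable, for every $S$.

Skinner \cite{Sk} proved weak approximation for smooth $Y$ with $n\geq17$, and Swarbrick Jones \cite{SJ} proved it for arbitrary $Y$ with $n\geq19$. Both use the circle method. Results in fewer variables have required special subvarieties. Harari treats smooth $Y$ containing a rational line when $n\geq5$ \cite{H1}, and $Y$ with two conjugate singular points when $n\geq7$ (\cite{H2}; see \cite[Section 1]{SJ}). Colliot-Th\'el\`ene and Salberger \cite{CS} treat everywhere locally soluble $Y$ with three conjugate singular points when $n\geq6$, and give counterexamples when $n=5$.

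We shall assume that $Y(k)\neq\emptyset$, and ask how the rational points are distributed. The assumption is automatic if $n\geq16$ (Pleasants \cite{Pl}), if $n\geq10$ and $Y$ is smooth (Browning and Vishe \cite{BV}), or if $n\geq10$ and $k=\mathbb{Q}$ (Bonolis, Browning, Glas and Wang \cite{BBGW}).

Call a smooth real point $x$ of $Y$ \emph{hyperbolic} if no real line cuts $Y$ in $x$ and two non-real points. An example is any point on the spherical component of a smooth cubic with disconnected real locus.

\begin{theorem}\label{T1}
Suppose that $n\geq7$ and $Y(k)\neq\emptyset$. Then every point of $\Ysm(k_S)$ that has no hyperbolic real component is approximable. In particular, $\Ysm$ satisfies weak approximation if $k$ is totally imaginary.
\end{theorem}

We deduce this from a result that holds in fewer variables. For a point $x$ of a smooth plane cubic, let $\tau(x)$ be the third point in which the tangent at $x$ meets the curve. With a flex as origin, $\tau$ is multiplication by $-2$.

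\begin{theorem}\label{T2}
Suppose that $Y(k)\neq\emptyset$, and that either $n\geq6$, or $n=5$ and $Y$ is smooth. For each $\nu\in S$ let $E_\nu$ be a smooth plane section of $Y$ over $k_\nu$, and let $x\in\prod_{\nu\in S}E_\nu(k_\nu)$. Then $\tau^5(x)$ is approximable. If $Y$ is smooth, then $\tau(x)$ is approximable.
\end{theorem}

\begin{corollary}
Suppose that $Y$ is smooth, $n\geq5$ and $Y(k)\neq\emptyset$. If $L/k$ is any quadratic extension in which no place of $S$ splits, then the closure of $Y(L)$ in $Y(L\otimes_k k_S)$ contains $Y(k_S)$.
\end{corollary}

The range of Theorem \ref{T2} cannot be enlarged. Since $-2\equiv1\pmod 3$, a Brauer--Manin obstruction of order 3 is unaffected by $\tau$. Such obstructions occur on smooth cubic surfaces with a rational point \cite{CKS}, and on the singular threefolds of \cite[Section 8]{CS}.

For smooth $Y$ with $n\geq5$, Colliot-Th\'el\`ene's conjecture predicts more than we prove. We do not establish the Hasse principle. Nor can we remove the last application of $\tau$ in Theorem \ref{T2}, and this is why hyperbolic points are excluded from Theorem \ref{T1}.

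\section{Structure of the Proof}

Throughout, $n\geq4$ and $Y(k)\neq\emptyset$. Then $Y$ is unirational \cite[Proposition 1.3]{CS}, and we fix a dominant map $\rho:\Aff^{n-2}\dashrightarrow Y$. For a finite extension $L/k$ put $L_S=L\otimes_k k_S$, and let $Z(L)$ be the closure of $\Ysm(L)$ in $\Ysm(L_S)$. We write $x\circ y$ for the third point on the chord through $x$ and $y$, $H$ for the class of a line section, and $\sim$ for rational equivalence. The symmetric trilinear form of $C$ is written $C(\cdot,\cdot,\cdot)$.

Our first lemma passes from zero-cycles to rational points on a surface.

\begin{lemma}\label{L1}
Let $X$ be a smooth cubic surface over $k$ with $X(k)\neq\emptyset$. Let $x\in\prod_{\nu\in S}E_\nu(k_\nu)$, where the $E_\nu$ are smooth plane sections of $X$. If there is a zero-cycle $z$ on $X$ with $z\sim x_\nu$ on $X_{k_\nu}$ for all $\nu\in S$, then $\tau(x)$ lies in the closure of $X(k)$.
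\end{lemma}

The proof lowers the degree of a cycle by moving it on auxiliary curves, following Coray \cite{Co} and Colliot-Th\'el\`ene \cite{CT}. Its last step uses twisted cubics tangent to $X$; related constructions appear in the work of Alexeev and Schreieder \cite{AS}. Four points span at most a $\PP^3$, so Lemma \ref{L1} lets us descend through small extensions in any dimension.

\begin{lemma}\label{L2}
Let $x\in\prod_{\nu\in S}E_\nu(k_\nu)$, where the $E_\nu$ are smooth plane sections of $Y$, and suppose that $x\in Z(L)$. If $[L:k]=2$, then $\tau(x)\in Z(k)$. If $[L:k]=4$ and $\dim\Ys\leq n-5$, then $\tau^3(x)\in Z(k)$.
\end{lemma}

It remains to approximate $x$ over a tower of such extensions. We take the empty set to have dimension $-1$.

\begin{lemma}\label{L3}
Suppose that $n\geq5$ and $\dim\Ys\leq n-6$. Every $x\in\Ysm(k_S)$ lies in $Z(L)$ for some $L$ obtained from $k$ by at most two quadratic extensions and at most one quartic extension.
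\end{lemma}

This is the main step. After such an extension, the difference of two given local points becomes a global 3-torsion point on the Jacobian of a plane section. A Brauer class may prevent this point from being represented by a divisor. We remove that class while staying inside one cubic surface, by a form of Salberger's method \cite{Sa}.

\begin{lemma}\label{L4}
Suppose that $n\geq6$ and $\dim\Ys\geq n-5$. Then the conclusion of Lemma \ref{L3} holds, and no quartic extension is needed if $\dim\Ys>n-5$.
\end{lemma}

The first assertion of Theorem \ref{T2} follows from Lemmas \ref{L2}, \ref{L3} and \ref{L4}. Indeed, descending the tower costs at most $1+1+3$ applications of $\tau$, and $Z(k)$ is stable under $\tau$. The remaining deductions are made in Section \ref{last}.

We record two facts of a familiar kind (compare \cite{SD} and \cite{Ko}).

\begin{lemma}\label{open}
Let $x\in\Ysm(k_S)$. There are neighbourhoods $\Omega_\nu$ of $x_\nu$ in $Y(\bar k_\nu)$ with the following property. For every finite $L/k$, the set of points of $Y(L_S)$ whose components lie in the $\Omega_\nu$ is either contained in $Z(L)$ or disjoint from it.
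\end{lemma}

\begin{proof}
Take a general $s_0\in k^{n-2}$ and put
\begin{equation}\label{g}
g(s,y)=\rho(s)\circ(\rho(s_0)\circ y).
\end{equation}
Near each $(s_0,x_\nu)$ this map is regular and \'etale in $s$, and $g(s_0,y)=y$. By the inverse function theorem, any $y,y'\in Y(L_S)$ near $x$ satisfy $y'=g(s,y)$ for some $s\in L_S^{n-2}$. Since $L$ is dense in $L_S$, it follows that $y\in Z(L)$ implies $y'\in Z(L)$.
\end{proof}

Thus $Z(L)$ is open and closed, and we may replace $x$ by any nearby point. We may also ignore the places at which $\Ysm(k_\nu)$ is connected, in particular the complex places. Clearly $Z(L)$ is stable under $\circ$, and hence under $\tau$ by passing to the limit.

\begin{lemma}\label{const}
Let $X_0$ be a smooth cubic surface over a local field $F$ of characteristic zero, and let $x_0\in X_0(F)$. Let $x,x'$ be points of a cubic surface $X$, all defined over a finite extension $F'/F$. If $(X,x,x')$ is close enough to $(X_0,x_0,x_0)$, independently of $F'$, then $x\sim x'$ on $X$.
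\end{lemma}

\begin{proof}
There is a very free curve $f:\PP^1_F\to X_0$ with $f(0)=x_0$ \cite[Theorem 1.4]{Ko}. On the space of maps from $\PP^1$ to varying cubic surfaces, evaluation at $0$ and $\infty$ is smooth at $f$. So both $x$ and $x'$ are joined by rational curves over $F'$ to any one point of $X(F')$ near $f(\infty)$.
\end{proof}

\section{Proof of Lemma 1}

Let $\cZ$ be the union over $N$ of the closures of $(\Sym^NX)(k)$ in $(\Sym^NX)(k_S)$. It is stable under addition. We call cycles defined over $k$ \emph{global}.

Every global effective cycle is an interior point of $\cZ$. To see this, note that \eqref{g} gives an \'etale map from an open subset of $\Aff^2_{k(y)}$ to a neighbourhood of any closed point $y$. On $\Aff^2$, global cycles are dense among local ones, because any finite collection of local \'etale algebras of the same degree comes from a global algebra.

\subsection*{Adding a cycle}
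We claim that there are $\tilde x\in X(k_S)$, arbitrarily close to $x$, and $b\in\cZ$ such that
\begin{equation}\label{stable}
\tilde x+b\in\cZ,\qquad \tilde x_\nu+b_\nu\text{ is reduced for each }\nu\in S.
\end{equation}
By Lemma \ref{const} we may assume that each $x_\nu$ is algebraic over $k$. For each $\nu$ there is a morphism $f:\PP^1\to\Sym^NX$ over $k_\nu$ with $f(0)-f(\infty)=x_\nu-z$. A variety over the algebraic closure of $k$ in $k_\nu$ has a point over that field as soon as it has one over $k_\nu$. So we may take $f$ to be defined over a number field $K\subset k_\nu$.

Choose $t\in\PP^1(K)$ tending to $0$ at the place given by $K\subset k_\nu$, and to $\infty$ at the other places above $S$. Put $b^{(\nu)}=N_{K/k}f(\infty)$. Then $N_{K/k}f(t)$ tends to $b^{(\nu)}+x_\nu-z$ at $\nu$, and to $b^{(\nu)}$ at the other places of $S$. Summing over $\nu$ and adding the positive part of $z$, we obtain $x+b_0\in\cZ$ with $b_0$ global and effective.

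Let $b_1$ be a global effective cycle whose support contains every $x_\nu$. Then $b_1-x+x'\in\cZ$ for all $x'$ near $x$, so $x'+b_0+b_1\in\cZ$. Choose $x'$ off the support of $b_0+b_1$. Global cycles are interior points, so $\cZ$ contains reduced cycles arbitrarily near $x'+b_0+b_1$. Such a cycle has the form $\tilde x+b$ with $b$ near $b_0+b_1$, and therefore $b\in\cZ$. This proves \eqref{stable}.

\subsection*{Removing a cycle}

\begin{lemma}\label{cancel}
Let $X'$ be a blow-up of $X$ in rational points and let $D$ be a divisor on $X'$. Let $a,b$ be effective cycles over $k_S$ avoiding the centres, with $a+b$ reduced. Suppose that each $a_\nu+b_\nu$ lies on a smooth geometrically connected curve $\Gamma_\nu\in|D|$ over $k_\nu$, with
\begin{equation}\label{van}
H^1(\Gamma_\nu,\OO(a_\nu))=H^1(\Gamma_\nu,\OO(D-a_\nu-2b_\nu))=0.
\end{equation}
If $a+b$ and $b$ lie in $\cZ$, then so does $a$.
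\end{lemma}

\begin{proof}
We have $H^1(X',\OO)=0$. So by \eqref{van}, any subdivisor of a member of $|a_\nu+2b_\nu|$ imposes independent conditions on $|D|$. A global cycle near $a+b$ therefore lies on a global curve near the $\Gamma_\nu$. On this curve it is non-special, so its linear system has the same dimension as $|a_\nu+b_\nu|$. By weak approximation in projective space, every $e\in\prod_\nu|a_\nu+b_\nu|$ lies in $\cZ$.

Since $a_\nu$ is non-special, we can choose $e$ reduced and disjoint from $b$. Approximate $e$ and $b$ by global cycles $e'$ and $b'$. As before, $e'+b'$ lies on a global curve near the $\Gamma_\nu$. On this curve $e'-b'$ is non-special, and $|e'-b'|$ has a global member near $a$.
\end{proof}

We apply this to curves cut out by forms of degree $d$ with $j\leq2$ assigned general double points. They have genus and anticanonical degree
\[
g=1+\tfrac32d(d-1)-j,\qquad h=3d-2j,
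\]
and $D$ has degree $2g-2+h$ on them. Let $a=\tilde x+O_1+\dots+O_{N-1}$, and suppose that
\begin{equation}\label{range}
g\leq N\leq g-1+h-2\deg b.
\end{equation}
Take the $O_i$ to be general points of a smooth member through $\tilde x_\nu+b_\nu$. Then $a_\nu$ is non-special. The class $D-a_\nu-2b_\nu$ has degree at least $g-1$. It is a general class if $N>g$, or if $b$ is itself a general point, and then \eqref{van} holds. In that case the $O_i$ impose independent conditions on the curves through $\tilde x_\nu+b_\nu$. Hence a suitable $\Gamma_\nu$ exists for all $(O_i)$ in a dense open subset of $X^{N-1}$, and we may take the $O_i$ to be $k$-rational.

First take $b$ as in \eqref{stable}, with $j=0$, $d$ large and $N=g+1$. Lemma \ref{cancel} shows that $\tilde x+O_1+\dots+O_g\in\cZ$ for general $O_i\in X(k)$. Now remove the $O_i$ one at a time, taking $b=O_N$. Condition \eqref{range} can be met for every $N\geq3$: use $(d,j)=(2,1)$ for $N=3$, use $(2,0)$ for $4\leq N\leq7$, and use $d\geq3$ with $j\in\{0,2\}$ for $N\geq8$. Each of these systems is ample, has no base points, and embeds the complement of the exceptional curves. So each has a smooth connected member through $\tilde x_\nu$. We conclude that
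\begin{equation}\label{three}
\tilde x+O_1+O_2\in\cZ\quad\text{for general }O_1,O_2\in X(k).
\end{equation}

\subsection*{From degree three to degree one}
Put $(p_1,p_2,p_3)=(\tilde x,O_1,O_2)$ and let $p_4\in X(k)$ be general. Given distinct $t_1,\dots,t_4\in\PP^1$, the twisted cubics with $t_i\mapsto p_i$ are the maps $t\mapsto\sum\lambda_ip_i/(t-t_i)$. Tangency to $X$ at $p_1,p_2,p_3$ amounts to three linear equations in the $\lambda_i$. Suppose that they determine a unique twisted cubic, and that it is not contained in $X$. It then cuts out $2p_1+2p_2+2p_3+p_4$ and a residual cycle of degree 2.

This residual cycle lies in $\cZ$. Indeed, by \eqref{three} we can approximate $p_1+p_2+p_3$ by a point over a cubic \'etale $k$-algebra $A$. We then approximate $(t_1,t_2,t_3)$ in $\PP^1(A)$ and $t_4$ in $\PP^1(k)$, and the resulting twisted cubic is defined over $k$.

Take $(t_1,\dots,t_4)=(0,1,\infty,\varepsilon^{-1})$, and write the curve as
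\[
\frac{\lambda_1p_1}{t}+\frac{\lambda_2p_2}{t-1}+p_3+\frac{\varepsilon\mu p_4}{\varepsilon t-1}.
\]
With $a_{ij}=C(p_i,p_i,p_j)$, the equations are
\begin{gather*}
a_{12}\lambda_2+\varepsilon a_{14}\mu=a_{13},\qquad
a_{21}\lambda_1+\frac{\varepsilon a_{24}\mu}{\varepsilon-1}=-a_{23},\\
a_{31}\lambda_1+a_{32}\lambda_2+a_{34}\mu=0.
\end{gather*}
The $a_{ij}$ with $i\neq j$ are non-zero, so there is a unique solution for $\varepsilon$ near $0$. For $\varepsilon=0$ it gives the conic through $p_3$ that is tangent to $X$ at $p_1$ and $p_2$. Its sixth point on the smooth plane section through $p_1,p_2,p_3$ is
\[
y\sim2H-2p_1-2p_2-p_3.
\]
By generality $y\neq p_3$, so $\mu\neq0$. Substituting $t=\varepsilon^{-1}+s$, we see that the twisted cubic tends to the union of this conic and the line $p_3p_4$ as $\varepsilon\to0$. Hence $y+(p_3\circ p_4)\in\cZ$.

The chord through a global cycle of degree 2 meets $X$ again in a rational point. So $y\circ(p_3\circ p_4)$ lies in the closure of $X(k)$. The same is then true of $y$, and of
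\[
(y\circ p_3)\circ\tau(p_2)=\tau(p_1).
\]
Finally, take $O_1,O_2$ close to a rational point outside the tangent planes at the $\tilde x_\nu$. By Lemma \ref{open}, the direction $O_1O_2$ can be prescribed approximately at each place. So the plane $p_1p_2p_3$ can be made to cut out a tangent line at $\tilde x_\nu$ as close as we like to any given one. Letting $\tilde x\to x$ proves Lemma \ref{L1}.

\section{Proof of Lemma 2}

Suppose that $[L:k]=2$. Choose $y_\nu\in E_\nu(L\otimes k_\nu)$ near $x_\nu$ and distinct from its conjugate $\bar y_\nu$. By Lemma \ref{open} we can approximate $(y_\nu)$ by some $y\in Y(L)$. Then $y\circ\bar y$ is a $k$-point near $\tau(x)$.

Suppose that $[L:k]=4$. Since $\dim\Ys\leq n-5$, each $E_\nu$ lies on a smooth surface section $X_\nu$. Choose $y_\nu\in X_\nu(L\otimes k_\nu)$ near $x_\nu$ whose four conjugates span a $\PP^3$, and approximate $(y_\nu)$ by some $y\in Y(L)$. The conjugates of $y$ span a smooth surface section $X$ over $k$, close to the $X_\nu$. Alexeev and Schreieder \cite[Theorem 1.1]{AS} have shown that a smooth cubic surface in characteristic zero with a closed point of degree 4 has a rational point. So $X(k)\neq\emptyset$.

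Take plane sections of $X$ near the $E_\nu$, and a point $x'$ on them near $x$. By Lemma \ref{const},
\[
N_{L/k}(y)-H\sim4x'_\nu-H\sim\tau^2(x'_\nu)\quad\text{on }X_{k_\nu}.
\]
Lemma \ref{L1} gives $\tau^3(x')\in Z(k)$, and we let $x'\to x$.

\section{Proof of Lemma 3}

By a \emph{triangle} we mean a plane cubic that consists geometrically of three non-concurrent lines. The arithmetic input is the following.

\begin{lemma}\label{untwist}
Let $k$ be totally imaginary. Let $X$ be a smooth cubic surface over $k$ whose lines have Galois group $W(E_6)$. Let $E$ be a smooth plane section and let $T$ be a $k$-point of order $3$ on its Jacobian. Suppose that whenever $E(k_u)=\emptyset$, we have $u\nmid6$, the reduction of $X$ at $u$ is smooth, and that of $E$ is a triangle. Let $S$ be a finite set of finite places at which $E$ has points. Then there is a zero-cycle $z$ on $X$ with $z\sim T$ on $X_{k_\nu}$ for all $\nu\in S$.
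\end{lemma}

\begin{proof}
Let $M$ be the variety of pairs consisting of a smooth plane section and a point of order 3 on its Jacobian. It is \'etale of degree 8 over an open subset of the dual projective space. Put $m=(E,T)\in M(k)$.

The Leray spectral sequence gives a class $\beta\in\Br(M)[3]$ whose value at a point vanishes exactly when the corresponding divisor class contains a rational divisor. In particular it vanishes if the curve has a rational point. Let $U$ be the finite set of places at which $\beta(m)\neq0$. It is disjoint from $S$. We may assume that $U\neq\emptyset$, since otherwise a divisor representing $T$ will serve.

\emph{Step 1: a curve through $m$.} The 45 tritangent planes form one closed point $\xi$ of the dual space. They all cut out triangles, since a smooth cubic surface has at most 18 Eckardt points. Let $\Pi$ be a linear form defining $E$, primitive at $U$.

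Let $u\in U$. The reduction of $\Pi$ lifts to a tritangent plane $\xi_u$ over $\oo_u$. After scaling $\xi_u$, we can write $\Pi=\xi_u+r_u\eta_u$, where $|r_u|<1$ and $\xi_u,\eta_u$ are independent modulo $u$. As $E(k_u)=\emptyset$, Frobenius permutes the vertices of the reduced triangle cyclically. So $\eta_u$ vanishes at none of them, for otherwise it would vanish at all three.

Choose a generator $\theta$ of $k(\xi)$ with the following property for each $u\in U$: the conjugate $\theta_u\in k_u$ corresponding to $\xi_u$ has $|\theta_u|=|r_u|$, and every other conjugate $\theta'$ has $|\theta'|>1$. Consider the affine space of polynomials $\gamma(t)$, of large bounded degree and with values in linear forms, such that $\gamma(0)=\Pi$ and $\gamma(\theta)$ is a scalar multiple of $\xi$. Over $k_u$ it contains
\begin{equation}\label{gam}
\Big(\Pi-\frac{r_u}{\theta_u}\,t\,\eta_u\Big)\prod_{\theta'\neq\theta_u}\Big(1-\frac{t}{\theta'}\Big).
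\end{equation}

Near a triangle the dual surface of $X$ has three smooth branches, tangent to the planes dual to the vertices $v_1,v_2,v_3$. So for general $\gamma$, the Jacobian of the section $\gamma(t)$ has type $I_3$ at $t=\theta$. Up to cubes and a constant, the leading coefficient of its Tate parameter is $\prod_i\gamma'(\theta)(v_i)$. This is geometrically a product of three independent linear functions of $\gamma$. By Hilbert's irreducibility theorem with weak approximation \cite{Ek}, we can choose $\gamma$ over $k$, close to \eqref{gam} for all $u\in U$, so that the leading coefficient is not a cube in the quadratic extension of $k(\xi)$ that orients the triangle.

Of the eight points of order 3 above $t=\theta$, two lie in the subgroup $\mu_3$ of the Tate curve. These extend to $\Pic^0$ of the triangle, so $\beta$ is unramified there. The other six form a single closed point $R$. This follows from our choice of $\gamma$, because the odd permutations of the triangle occur in the Galois group and act by $-1$ on the group of components.

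Pull $M$ back along $\gamma$, let $\Gamma^\circ$ be the component containing $m$, and let $\Gamma$ be its smooth completion. Put $B=\Gamma\setminus\Gamma^\circ$ and $B'=B\setminus R$. Then $B'$ contains the points above $t=\infty$.

\emph{Step 2: local functions.} Let $u\in U$ lie above the prime $p$, and put $s=t-\theta_u$. By \eqref{gam}, the discriminant of the section $\gamma(t)$ is $s^3$ times a unit of $\oo_u[[s]]$. The 3-torsion is unramified along $s=0$, so by purity it extends to a finite \'etale scheme over this henselian ring. Hence $m$ extends to a section. In other words, the disc $|s|<1$ lifts to a disc in $\Gamma$ that contains $m$ and meets $B$ only at its centre.

On this disc $\beta$ comes from $\Br(\oo_u[[s]][1/s])$. It is therefore a cyclic algebra $(\chi_u,s)$, where $\chi_u$ is an unramified character of $k_u$. We have $\chi_u\neq0$ because $u\in U$. So the centre lies above $R$, and in particular $R\in B$. Let $m'$ be a $k_u$-point of the disc at which $s$ is a non-zero cube. Then $\beta$ vanishes at all closed points near $m'$.

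Let $J$ be the generalised Jacobian of $\Gamma$ with modulus $B'$. Map the disc to $J$ with $m\mapsto0$. By Abhyankar's lemma, the pull-back of multiplication by an integer prime to $p$ is a geometrically trivial covering. It has a rational point above $m$, and hence also above $m'$. So $m'-m$ is divisible in $J(k_u)$ by every integer prime to $p$. The group $J(k_u)$ has an open pro-$p$ subgroup with finitely generated quotient, and it follows that $p^i(m'-m)\to0$.

For fixed large $N_0$, the Abel map from $\Sym^{N_0}(\Gamma\setminus B')$ to $J$ is smooth, and so is open on $k_u$-points. Choose a large $N\equiv1\pmod3$ divisible by a high power of each of our primes $p$. We obtain functions $\varphi_u\in H^0(\Gamma_{k_u},\OO(Nm))$ that equal $1$ on $B'$ and have all $N$ of their zeros near $m'$.

\emph{Step 3: a global function.} Let $\chi\in H^1(k(R),\mathbb{Z}/3)$ be the residue of $\beta$ at $R$. Choose a finite set of finite places $\Sigma\supset S\cup U$, containing those above 3. We take it so large that, over the ring of $\Sigma$-integers, $\Gamma$ has a smooth proper model, the closure of $B\cup\{m\}$ is \'etale, $\beta$ extends to the complement of the closure of $B$, and $\chi$ is unramified. Put $\varphi_\nu=1$ for $\nu\in\Sigma\setminus U$.

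The residues of $\beta\cup(\varphi_\nu)$ on $\Gamma_{k_\nu}$ have corestrictions summing to zero. For every $\nu\in\Sigma$ this gives
\begin{equation}\label{rec}
\Cor(\chi,\varphi_\nu(R))=\pm N\beta(m)\quad\text{in }\Br(k_\nu),
\end{equation}
with a sign independent of $\nu$. By Dirichlet's theorem there is $c\in k(R)^*$ that is close to $\varphi_\nu(R)$ for $\nu\in\Sigma$, has valuation 1 at one further prime $\mathfrak p$, and is a unit elsewhere. The local invariants of $\beta(m)$ sum to zero. So \eqref{rec} and the reciprocity law for $(\chi,c)$ show that $\chi$ is trivial at $\mathfrak p$.

As $N$ is large, $H^1(\OO(Nm-B))$ vanishes on the model. Hence the model carries a section $\varphi$ of $\OO(Nm)$ equal to $1$ on $B'$ and to $c$ at $R$. By strong approximation we can take $\varphi$ close to $\varphi_\nu$ for all $\nu\in\Sigma$.

Let $y$ be a zero of this section. Then $\beta(y)$ vanishes above $\Sigma$, because $y$ is close to $m$ or to $m'$ there. At any other finite place, either $y$ does not meet $B$, or it meets $R$ at $\mathfrak p$. In both cases $\beta$ is unramified on the henselisation of the model at the reduction of $y$, so the local invariant vanishes. Thus $\beta(y)=0$, and $y$ determines a class of zero-cycles on $X_{k(y)}$.

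Let $z$ be the sum of the norms of these cycles over the zeros of $\varphi$, with multiplicities. For $\nu\in S$, write $T=Q-P$ with $P,Q\in E(k_\nu)$. At each place above $\nu$, the class attached to $y$ is the difference of a point near $Q$ and a point near $P$. Lemma \ref{const} now gives $z\sim NT=T$ on $X_{k_\nu}$.
\end{proof}

We turn to Lemma \ref{L3}. Cutting by a general $\PP^4$ through a rational point and passing near $x$, we may assume that $Y$ is a smooth threefold. After one quadratic extension, $k$ contains a primitive cube root of unity $\omega$. We may then assume that $S$ consists of finite places, and we are free to enlarge it.

\subsection*{Adapted planes}
Let $\ell$ be a line meeting $Y$ in three distinct points. The zeros $e_1,e_2$ of the Hessian of $C|_\ell$ satisfy $C(e_1,e_1,e_2)=C(e_1,e_2,e_2)=0$. Call a plane \emph{adapted} to $\ell$ if it is spanned by $\ell$ and a point $e_3$ with
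\begin{equation}\label{adapt}
C(e_i,e_i,e_3)=C(e_i,e_3,e_3)=0\qquad(i=1,2).
\end{equation}
These equations describe the intersection of two conics in a plane disjoint from $\ell$. The section by an adapted plane has the form
\[
ax_1^3+bx_2^3+cx_3^3+dx_1x_2x_3=0,\qquad ab\neq0.
\]
If it is smooth, then the points of $\ell\cap Y$ are flexes. They are permuted cyclically by $\mathrm{diag}(1,\omega,\omega^2)$, which is translation by a point $T$ of order 3. Interchanging $e_1$ and $e_2$ changes the sign of $T$.

We need some dimension counts. A plane section has a triple point at $y$ only if the plane is tangent to $Y$ at $y$ and the second fundamental form vanishes on it. The Gauss map of $Y$ is finite. So this ternary form is degenerate at most on a surface, and is zero at only finitely many points. Hence the planes whose section has a triple point form a closed family of dimension at most 2. We call them \emph{bad}. A general hyperplane through a triangle has smooth section, and that section has only 45 tritangent planes. So triangles form a family of dimension 3.

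A singular adapted section is either a union of three lines, or an irreducible nodal cubic whose flexes lie on $\ell$. In both cases the pairs of a line and a plane form a family of dimension at most 5, whereas lines form a family of dimension 6. A smooth section is adapted to only finitely many lines. Therefore, for general $\ell$, the scheme \eqref{adapt} has length 4 and the adapted planes are general planes. They form a finite \'etale covering of a dense open set of lines.

For a general plane, the pencil of hyperplanes containing it is a Lefschetz pencil, with monodromy $W(E_6)$. By Bertini's theorem, the map from $\Aff^3$ to this pencil induced by $\rho$ has geometrically irreducible generic fibre. So the monodromy over $\Aff^3$ is still $W(E_6)$.

Let $\mathcal B$ be the variety of pairs $(e,\ell)$, with $e\in\ell$, such that the Hessian of $C|_\ell$ vanishes at $e$. Its fibre over $e$ is the quadric
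\[
C(e)C(e,y,y)=C(e,e,y)^2
\]
in the $\PP^3$ of lines through $e$. This quadric is smooth for general $e$.

The pairs in $\mathcal B$ with $\ell$ in a bad plane form a set of dimension at most 4. This is clear where the Hessian of $C|_\ell$ is non-zero. If it is zero, then either $\ell\subset Y$, or $\ell$ is an isotropic line of a degenerate second fundamental form. Such lines form a family of dimension at most 3, so the bound holds in this case too.

Now let $\mathcal F$ be the 8-dimensional flag variety of pairs consisting of a point $e$ and a pencil of lines through $e$. Let $\mathcal F_0$ be the closed set on which the pencil contains a line $\ell$ that lies in a bad plane and has $(e,\ell)\in\mathcal B$. Then $\dim\mathcal F_0\leq4+2=6$.

\subsection*{The global construction}
Fix a chart $\Aff^8\subset\mathcal F$. Enlarge $S$ so that for every finite place $u\notin S$:
\begin{enumerate}
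\item $u\nmid6$ and $Y$ has smooth reduction;
\item the definition of $\mathcal F_0$ commutes with reduction, and $\Aff^8\setminus\mathcal F_0$ has a point modulo $u$;
\item for every triangle on the reduction over a finite extension $\mathbb F$ of the residue field, there is $s\in\mathbb F^3$ such that $\rho(s)$ and the triangle span a hyperplane with smooth section.
\end{enumerate}
The last condition holds for all but finitely many $u$, because the unsuitable $s$ lie on a hypersurface of bounded degree.

Let $O=\rho(s_0)$ be a general rational point. By Lemma \ref{open} we may assume that each line $\ell_\nu=Ox_\nu$ is general. Its Hessian points are defined over $k_\nu$, since $\ell_\nu\cap Y$ is split and $\omega\in k$. Choose the first Hessian point $e_\nu$ so that $T=x_\nu-O$. For each plane adapted to $\ell_\nu$, fix a hyperplane containing it, with smooth section and with the same field of definition. Choose also a pencil of lines through $e_\nu$ that is tangent at $\ell_\nu$ to the fibre of $\mathcal B$, and is not contained in that fibre.

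The complement of a closed set of codimension at least 2 in affine space satisfies strong approximation away from the infinite places \cite{CX}. So there is a $k$-point of $\mathcal F$ that is close to the chosen local points and avoids $\mathcal F_0$ modulo every $u\notin S$. Its pencil meets $\mathcal B$ in two pairs $(e,\ell)$. By the tangency, \emph{both} are close to $(e_\nu,\ell_\nu)$ for every $\nu\in S$. After a second quadratic extension, one of them is rational.

The scheme \eqref{adapt} has length 4, so it has a closed point of degree 1, 2 or 4. Let $L$ be its residue field. Over $L$ we obtain a smooth section $E$ by a general plane, and a point $T$ of order 3 on its Jacobian. At every place $w$ above $\nu\in S$ we have
\[
T=Q_w-P_w,
\]
where $P_w,Q_w\in E(L_w)$ are flexes close to $O$ and $x_\nu$ respectively.

Suppose that $E(L_w)=\emptyset$. Then $w$ is not above $S$, and the reduction of $E$ has no smooth rational point. So the reduction is geometrically a union of three lines. Its plane contains the reduction of $\ell$, and hence is not bad. Thus the reduction is a triangle.

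Let $X$ be the section of $Y$ spanned by $E$ and $O'=\rho(s)$, where $s\in L^3$ is chosen by \cite{Ek} subject to three conditions.
\begin{itemize}
\item At the places above $S$, the point $O'$ is close to $O$, and the hyperplane is close to the corresponding one fixed above.
\item At the finitely many places with $E(L_w)=\emptyset$, the reduction of $X$ is smooth. This is possible by (3).
\item The lines of $X$ have Galois group $W(E_6)$.
\end{itemize}
Lemma \ref{untwist} gives a cycle $z$ on $X$ with $z\sim Q_w-P_w$ for all $w$ above $S$. By Lemma \ref{const} we have $O'\sim P_w$, so $O'+z\sim Q_w$. Since $\tau(Q_w)=Q_w$ on $E$, Lemma \ref{L1} shows that $(Q_w)\in Z(L)$. Lemma \ref{open} then gives $x\in Z(L)$, which proves Lemma \ref{L3}.

\section{Proof of Lemma 4}

If $Y$ has a singular $L$-point, then it is $L$-rational. If it has three conjugate singular points over $L$, then $\Ysm$ satisfies weak approximation over $L$ by \cite{CS}. So we are done whenever a closed singular point of degree 1 or 3 appears over a permitted tower. By Lemma \ref{open}, we are also done if a linear section passing near $x$ becomes rational over such a tower. The sections below are chosen to be general subject to passing near $x$ and through a general rational point. They are geometrically integral and non-conical, and their singular points are singular on $Y$.

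Suppose first that $\dim\Ys>n-5$. Then a surface section is singular, either along a line or in at most four points. If there are four, they are linearly independent, and the Cremona transformation centred at them maps the surface birationally to a plane over $k$. Otherwise there is a closed singular point of degree at most 3, and at most a quadratic extension is needed.

Suppose now that $\dim\Ys=n-5$. A threefold section $Y'$ then has isolated singularities. We are done if one of them has degree at most 4.

Suppose that one has degree 5. Its conjugates are not coplanar, because conics with five common points have a common curve. If they spanned a $\PP^3$, then by transitivity any four would be independent. This is impossible, since no non-zero cubic form on $\PP^3$ is singular at five such points. So the conjugates are independent. The Cremona transformation centred at them maps $Y'$ birationally to a quadric with dense rational points, and $Y'$ is rational.

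In the remaining case we use the classification of singular cubic threefolds. There are at most ten singular points, and if six or more have the same type then they are nodes \cite{Vi}. So $Y'$ has $d$ conjugate nodes, with $6\leq d\leq10$, and no other singularities. By \cite{FW}, each plane in $Y'$ contains four nodes, and the number $p$ of planes satisfies
\[
p\in\{0,1,3\}\text{ if }d=6,\qquad p\in\{2,3\}\text{ if }d=7,\qquad p=5\text{ if }d=8.
\]
Moreover, if $d\geq9$ then $Y'$ has an equation $x_1x_2x_3+y_1y_2y_3=0$ over $\bar k$, in linear forms $x_i,y_j$ for which the nine planes $x_i=y_j=0$ are distinct. Transitivity forces $d\mid4p$, which leaves three cases.

\textbf{Case 1:} $d=6$ and $p=0$. Then $Y'$ is determinantal and carries two nets of cubic scrolls \cite{HT}. Each net is Galois-stable over a quadratic extension. On a smooth hyperplane section it defines a birational morphism to a Severi--Brauer surface. Such a section is therefore rational over that extension once it has a rational point.

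\textbf{Case 2:} $d=6$ and $p=3$. Each node lies on two planes, so the nodes fall into three pairs. The eight ways of selecting one node from each pair form four complementary couples. One couple is fixed over an extension of degree 1, 2 or 4, and one selection is fixed after at most a further quadratic extension. This gives a closed singular point of degree 1 or 3.

\textbf{Case 3:} $d\geq9$. We first extend the planes to $Y$. The lines lying on planes in general threefold sections form irreducible families of dimension $2(n-4)$. No such family covers $Y$. Otherwise it would have an $(n-5)$-dimensional subfamily through a general point, and so would cover the general threefold section. Each family therefore sweeps out a variety of dimension at most $n-3$. A variety of dimension $r$ contains at most a $(2r-2)$-dimensional family of lines, with equality only for a linear space. Hence every plane in $Y'$ is the trace of one of the finitely many $\PP^{n-3}$ contained in $Y$.

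Since $Y'$ is general, three of these spaces lie in a hyperplane whenever their traces do. So the forms $x_i,y_j$ extend to $\PP^{n-1}$, and $Y$ contains the reduced complete intersection $x_1x_2x_3=y_1y_2y_3=0$. After scaling, $C=x_1x_2x_3+y_1y_2y_3$ over $\bar k$. As $Y$ is not a cone, we have $n=6$ and the six forms are independent. Then $\Ys$ consists of the nine lines joining one triple of coordinate points to the other. Each triple is Galois-stable over a quadratic extension, and this completes the proof of Lemma \ref{L4}.

\section{Proof of the Theorems}\label{last}

\subsection*{Theorem \ref{T2} for smooth $Y$}
We already know that $\tau^5(x)\in Z(k)$. Take a general $y\in Y(k)$ near this point. By \cite{Ek}, there is a surface section $X$ through $y$ that is close to fixed smooth surface sections containing the $E_\nu$, and whose lines have Galois group $W(E_6)$. Choose plane sections of $X$ near the $E_\nu$, and a point $x'$ on them near $x$. Lemma \ref{const} gives
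\[
y\sim\tau^5(x'_\nu)\sim11H-32x'_\nu.
\]
So the classes $32x'_\nu$, for $\nu\in S$, come from one global cycle.

Let $K$ be the field of definition of a line on $X$, of degree 27. Then $X_K$ is a conic bundle over $\PP^1$ whose five singular fibres are conjugate, so $\Br(X_K)=\Br(K)$. Salberger \cite{Sa} has shown that on a conic bundle over $\PP^1$, every family of local classes of degree zero that is orthogonal to the Brauer group comes from a global class. Apply this to the classes $x'_\nu-y$ and take the norm. We find that the classes $27x'_\nu$ also come from a global cycle. Since 27 and 32 are coprime, so do the $x'_\nu$. Lemma \ref{L1} gives $\tau(x')\in Z(k)$, and we let $x'\to x$.

\subsection*{Theorem \ref{T1}}
If $Y$ has a closed singular point of degree at most 2, then either $Y$ is rational or Harari's result \cite{H2} applies. Suppose that it has none.

The second fundamental form $q_x$, which has $n-2$ variables, is then non-degenerate at a general point $x$. Otherwise the fibre of the Gauss map through a general rational point would be a $k$-linear space of positive dimension. On it $\nabla C$ would be a constant vector times a quadratic form, and a zero of that form would give a singular point of degree at most 2.

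A general surface section is normal, since a double line would contain rational singular points. It therefore contains only finitely many lines. So for general $x$, a general isotropic line of $q_x$ is not contained in $Y$. A general plane through such a line cuts out a smooth cubic with a flex at $x$.

Suppose first that $S$ contains no real place. We may assume that each $x_\nu$ is general. The form $q_{x_\nu}$ has rank at least 5, so its zeros over $k_\nu$ are Zariski dense on the quadric. Hence $x_\nu$ is a flex of a smooth plane section over $k_\nu$. Then $x=\tau^5(x)$ is approximable by Theorem \ref{T2}.

In general, choose a quadratic extension $L/k$ that is complex above the real places of $S$ and split at the others. For real $\nu$, the point $x_\nu$ is not hyperbolic, so it lies on a chord through two conjugate non-real points. For the other $\nu$, it lies on a chord through two general $k_\nu$-points. Thus $x=y\circ\bar y$ for some $y\in\Ysm(L_S)$. The case just proved gives $y\in Z(L)$, and therefore $x\in Z(k)$.

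\subsection*{The Corollary}
For smooth $Y$ with $n\geq5$ and general $x_\nu$, the form $q_{x_\nu}$ has rank at least 3. It is therefore isotropic over every quadratic field extension of $k_\nu$. As above, $x_\nu$ becomes a flex of a smooth plane section over $L\otimes k_\nu$, and Theorem \ref{T2} over $L$ gives $x\in Z(L)$.

\end{document}
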